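\documentclass[a4paper,10pt]{scrartcl}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb,amsthm,bbm,hyperref}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ind}{\mathbbm{1}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Failure of the invariance principle and of absolute continuity for the random walk on the exclusion process at zero speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

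\begin{abstract}
The random walk driven by the one-dimensional symmetric exclusion process is known to satisfy an invariance principle at all densities but at most one. We prove that the invariance principle fails when the speed is zero, however fast the environment moves and however weakly it acts on the walker. More generally, no non-trivial diffusive scaling limit can have stationary square-integrable increments. For the symmetric walk at density $1/2$ we also prove that every invariant law of the environment seen from the walker is singular with respect to the Bernoulli measure.
\end{abstract}

\section{Introduction and main results}

\subsection{Background and motivation}

A random walk in a dynamic random environment is expected to resemble a homogeneous walk if the environment forgets its past quickly enough. Bethuelsen and V\"ollering \cite{BV16} introduced a mixing condition along the possible paths of the walker. From it they derived a law of large numbers and an invariant law for the environment seen from the walker which is equivalent to the law of the environment. An annealed invariance principle followed in \cite{BV23}. The question behind this work, recalled in the introduction of \cite{BV16}, is whether these conclusions break down for natural environments that mix slowly. Avena and Thomann \cite{AT} conjectured, from simulations, that they do.

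The standard test case is the nearest-neighbour walk on the symmetric exclusion process on $\bZ$. Huveneers and Simenhaus \cite{HS15} proved an invariance principle in perturbative regimes with non-zero speed. Hil\'ario, Kious and Teixeira \cite{HKT} proved it for all densities outside an interval $[\rho_-,\rho_+]$, and Conchon-Kerjan, Kious and Rodriguez \cite{CKR} showed that this interval is a single point. Anomalous behaviour can therefore only occur at the critical density, which separates negative from positive speed. Whether it does occur is posed as an open problem in both \cite{HKT} and \cite{CKR}.

At zero speed, Huveneers \cite{Huv} predicts that the walker is eventually trapped by the density fluctuations, and that it still moves on the scale $\sqrt n$, up to possible logarithms. Simulations also show that walkers in a common environment cluster \cite{SB}. The rigorous results on fluctuations that we know of concern modified models. In \cite{JM} the walker is slowed down as the scaling parameter grows. In \cite{HS20} the environment follows the deterministic heat equation. The lower bounds of \cite{BHKT} are for other environments, which satisfy the FKG inequality.

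In this article we treat the original model. We show that at zero speed there is no invariance principle, for any values of the parameters (Theorem \ref{thm main}). At the symmetric point there is also no absolutely continuous invariant law for the environment process (Theorem \ref{thm singular}).

The proof of the first result is by contradiction. An exact identity shows that a Brownian walker would be insensitive to density changes of order $n^{-1/4}$, which is the size of the natural fluctuations on the time scale $n$. A decoupling inequality on exactly this scale then shows that two such walkers would avoid each other about as often as two independent ones. But this forces a strong response to changes of the density, stronger than any event depending on $O(\sqrt n)$ independent variables can have. This last step is in the spirit of the Harris criterion, in the form given in \cite{CCFS}.

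\subsubsection*{Outline}
The model and the two main theorems come next, and Section \ref{sec examples} lists consequences. Section \ref{sec tools} contains the identity, a formula for the response, and two decoupling inequalities. All longer proofs are in Section \ref{sec proofs}.

\subsection{The model}

Throughout we fix $\gamma>0$, $\rho\in(0,1)$ and $0<p_\circ<p_\bullet<1$, and put $\chi:=\rho(1-\rho)$. The case $p_\circ>p_\bullet$ is obtained by exchanging particles and holes. Constants $c,C$ may depend on these parameters.

\subsubsection*{The environment}
Let $\Omega_0:=\{0,1\}^{\bZ}$, with shifts $\theta_x\eta(y):=\eta(x+y)$, and let $\nu$ be the Bernoulli product measure of density $\rho$. Each edge of $\bZ$ carries a Poisson clock of rate $\gamma$. When it rings, the contents of the two endpoints are exchanged. We think of the contents as \emph{labels}, each of which keeps a \emph{colour} $0$ (hole) or $1$ (particle). The colours form the symmetric exclusion process $(\eta_t)$, whose semigroup we denote by $P_t$. In equilibrium, that is with $\eta_0\sim\nu$, we let $t$ run over $\bR$. The law of the process is then invariant under translations and reflections of space and of time.

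\subsubsection*{The random walk}
Let $(U_{x,n})_{x,n\in\bZ}$ be independent uniform variables on $[0,1]$, independent of the environment. The \emph{arrow} at $(x,n)$ is
\[
\omega(x,n):=\begin{cases}+1,& U_{x,n}\le p_\circ+(p_\bullet-p_\circ)\eta_n(x),\\ -1,&\text{otherwise.}\end{cases}
\]
The walker started from $(x,m)$ is given by $X^{x,m}_m=x$ and $X^{x,m}_{n+1}=X^{x,m}_n+\omega(X^{x,m}_n,n)$. The random walk is $X:=X^{0,0}$. We write $\bP$ for the joint (annealed) law in equilibrium, and $\bP_\eta$ for the joint law when $\eta_0=\eta$. The $\sigma$-algebra $\cF_n$ is generated by the environment up to time $n$ and the $U_{x,m}$ with $m<n$.

Two walkers for which $x+m$ has the same parity never cross, and they coalesce when they meet. Starting points of walkers that we compare are always rounded to have the same parity. Each $X^{x,m}_n$ is an increasing function of the arrows, and hence of the environment.

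\subsubsection*{The environment process}
The environment seen from the walker is the Markov chain $\eta^{EP}_n:=\theta_{X_n}\eta_n$ on $\Omega_0$.

\subsection{Main results}

Convergence of processes is convergence in law for the Skorokhod topology.

\begin{thm}[No invariance principle at zero speed]\label{thm main}
Let $(m_k)$ be any real sequence with $m_k=o(k)$. Then, under $\bP$,
\begin{equation}\label{eq rescaled}
\Big(\frac{X_{\lfloor nt\rfloor}-m_{\lfloor nt\rfloor}}{\sqrt n}\Big)_{t\ge0}
\end{equation}
does not converge, as $n\to\infty$, to a non-degenerate Brownian motion. More generally, it does not converge to any continuous process $Z$ with stationary increments and $0<E[Z_1^2]<\infty$.
\end{thm}

Thus, if the walk has a non-trivial square-integrable limit on the scale $\sqrt n$, this limit must age: its increments are not stationary.

\begin{thm}[Singularity]\label{thm singular}
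Let $\rho=1/2$ and $p_\bullet+p_\circ=1$. Then every invariant law of $(\eta_n^{EP})$ is singular with respect to $\nu$. Moreover, under $\bP$, the total variation distance between the law of $\eta_n^{EP}$ and $\nu$ tends to $1$.
\end{thm}

\begin{rem}
We do not determine the order of the fluctuations. Theorem \ref{thm main} concerns the normalisation $\sqrt n$ and the process as a whole. It does not exclude a limit under another normalisation, nor a Gaussian limit for the single variable $X_n/\sqrt n$.
\end{rem}

\section{Examples and applications}\label{sec examples}

\subsection{The symmetric walk}

Say that the invariance principle holds if, for some $v\in\bR$, the process $(X_{\lfloor nt\rfloor}-vnt)/\sqrt n$ converges under $\bP$ to a non-degenerate Brownian motion. When the drifts on particles and holes are opposite, we now know exactly when this happens.

\begin{cor}\label{cor phase}
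Let $p_\bullet+p_\circ=1$. For every $\gamma>0$, the invariance principle holds if and only if $\rho\ne1/2$.
\end{cor}

Indeed, for $\rho\neq1/2$ it holds by \cite[Theorem 1.1]{HKT}, since $\rho_-=\rho_+=1/2$ by \cite[Theorem 1.2 and Corollary 1.3]{CKR}. For $\rho=1/2$ the walks $X$ and $-X$ have the same law. This forces $v=0$, and Theorem \ref{thm main} applies. At zero speed there is no quenched invariance principle with deterministic centring and covariance either, since it would imply the annealed one.

\subsection{Clustering}

Start one walker from every even site at time $0$. Let $\pi_n$ be the expected number of walkers at the origin at time $2n$, given the whole environment. Then $\bE\pi_n=1$.

\begin{cor}\label{cor cluster}
Let $\rho=1/2$ and $p_\bullet+p_\circ=1$. Then $\pi_n\to0$ in probability.
\end{cor}

To see this, note that $g_{2n}(\eta):=\bE[\pi_n\mid\eta_{2n}=\eta]$ is the density of $\eta^{EP}_{2n}$ with respect to $\nu$. By Jensen's inequality and Theorem \ref{thm singular}, $\bE[\pi_n\wedge1]\le\int(g_{2n}\wedge1)\,d\nu\to0$.

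\section{Understanding the coalescing walkers}\label{sec tools}

\subsection{A duality identity}

We use the usual dual of a system of coalescing walks \cite{Arr,TW}. The dual walker from $(y,n)$ moves backwards in time, with $Y^{y,n}_n=y$ and $Y^{y,n}_{k-1}=Y^{y,n}_k-\omega(Y^{y,n}_k,k-1)$. If $x+m$ is even, $y+n$ is odd and $m\le n$, then
\begin{equation}\label{eq noncrossing}
X^{x,m}_n>y\iff Y^{y,n}_m<x .
\end{equation}
Put $\hX_n:=1-Y^{1,0}_{-n}$. This is the walk $X$ in the rotated field $\omega'(x,n):=\omega(1-x,-1-n)$, which under $\bP$ has the same law as $\omega$. So $\hX_n$ and $X_n$ have the same law. The first depends on negative times and the second on non-negative times, and both are increasing in the environment. The next theorem expresses their correlation through the law of one walker.

\begin{thm}\label{thm identity}
For all $n\ge1$ and $\alpha\in\bR$,
\begin{equation}\label{eq identity}
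\cos(\alpha)\,\bE\big[e^{i\alpha(\hX_n-X_n)}\big]=\bE\big[\cos\big(\alpha(2X_n-X_{2n}-1)\big)\big].
\end{equation}
\end{thm}

\begin{proof}
Let $A_\pm:=\pm1-Y^{\pm1,0}_{-n}$, so that $A_+=\hX_n$, and let $\lambda_\pm:=\bE[e^{i\alpha(A_\pm-X_n)}]$. Replacing $\omega$ by $\omega'$ exchanges $A_+$ and $X_n$. Replacing it by $\omega(-1-x,-1-n)$ exchanges $A_-$ and $X_n$. Hence $\lambda_\pm$ are real.

Let $u\equiv n\pmod 2$. By \eqref{eq noncrossing}, $X^{-u,-n}_0=0$ if and only if $u\in\{A_+,A_++2,\dots,A_-\}$. We always have $A_+\le A_-+2$, and the set is empty in the case of equality. Decompose according to the value $u$ of $X_n$ and translate $(u,n)$ to the origin. For $\sin\alpha\ne0$ this gives
\begin{align*}
\varphi:=\bE\big[e^{i\alpha(2X_n-X_{2n})}\big]
&=\bE\Big[e^{-i\alpha X_n}\sum_ue^{i\alpha u}\ind_{X^{-u,-n}_0=0}\Big]
=\frac{e^{i\alpha}\lambda_--e^{-i\alpha}\lambda_+}{2i\sin\alpha}.
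\end{align*}
The real part of $e^{-i\alpha}\varphi$ is therefore $\cos(\alpha)\lambda_+$. The remaining values of $\alpha$ follow by continuity.
\end{proof}

\subsection{Expansion of the response to the density}

The walker may meet the same label many times. We split the influence of a label according to time, which leads to a variant of Russo's formula.

For $(x,s)\in\bZ^2$ define a law $\bP^{x,s}$ as follows. Sample $\eta_s$ from $\nu$ off the site $x$. Run the exclusion process backwards from time $s$ with $x$ occupied, and independently forwards from time $s$ with $x$ empty. For a function $F$ of the arrows, let $\partial_{x,s}F$ be its value with $\omega(x,s)=+1$ minus its value with $\omega(x,s)=-1$.

\begin{lem}\label{lem russo}
Let $F$ be a function of the arrows in a finite set $\Lambda\subset\bZ\times\bZ_{\ge0}$, and let $S$ be the set of labels that visit $\Lambda$. Then
\begin{equation}\label{eq russo}
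\chi(p_\bullet-p_\circ)\sum_{(x,s)\in\Lambda}\bE^{x,s}[\partial_{x,s}F]=\sum_{y\in\bZ}\Cov(F,\eta_0(y))\le\big(\bE[F^2]\,\bE|S|\big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Name the labels by their positions at time $0$. Given the clocks, the colours are independent and $F$ depends only on those in $S$. So the middle term equals $\bE[F\sum_{y\in S}(\eta_0(y)-\rho)]$, and the inequality is Cauchy--Schwarz.

Let $F^{y,s}$ be the value of $F$ when label $y$ is given colour $1$ before time $s$ and colour $0$ from time $s$ on. Then $\Cov(F,\eta_0(y))=\chi\sum_{s\ge0}\bE[F^{y,s+1}-F^{y,s}]$. If $y$ is at $x$ at time $s$, the difference equals $\ind_{p_\circ<U_{x,s}\le p_\bullet}\,\partial_{x,s}F$, evaluated in the recoloured environment. Now sum over $x$ instead of $y$. For fixed $(x,s)$ the recoloured environment has law $\bP^{x,s}$.
\end{proof}

\subsection{Decoupling on the diffusive scale}

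Let $p_t$ be the transition kernel of one label, which jumps to each neighbour at rate $\gamma$. For bounded $f\colon\bZ\to\bR$ put
\[
\norm{f}_{(n)}:=n^{-1/4}\sum_xe^{-|x|/\sqrt n}\,|(p_n*f)(x)| .
\]
Since $\norm{p_n}_2\le Cn^{-1/4}$, we have $\int\norm{\eta-\rho}_{(n)}\,d\nu\le C$. Let $\nu^{\pm b,n}$ be the product measure with densities $\rho\pm bn^{-1/4}\ind_{|x|\le b\sqrt n}$.

\begin{thm}[Decoupling in time]\label{thm time}
For all $B,R,\kappa>0$ there is $b>0$ such that the following holds for all large $n$. If $\norm{\eta-\rho}_{(n)}\le B$, then the exclusion process started from $\eta$ can be coupled with exclusion processes $\eta^\pm$ started from $\nu^{\pm b,n}$ so that, with probability at least $1-\kappa$,
\[
\eta^-_t(x)\le\eta_{3n+t}(x)\le\eta^+_t(x)\qquad\text{for all }|x|\le R\sqrt n,\ 0\le t\le Rn .
\]
\end{thm}

\begin{thm}[Decoupling in space]\label{thm space}
For every $\kappa>0$ there is $a>0$ such that the following holds for all large $n$. Let $F$ and $G$ be increasing $[0,1]$-valued functions of the environment in $(-\infty,-a\sqrt n)\times[0,n]$ and in $(a\sqrt n,\infty)\times[0,n]$, respectively. Then $|\Cov(F,G)|\le\kappa$ under $\bP$.
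\end{thm}

Decoupling of the exclusion process by sprinkling and repeated matching is due to Baldasso and Teixeira \cite{BT}. A version for fixed initial configurations is in \cite{CKR}, and spatial decoupling is used in \cite{HKT}. Those results have much smaller errors, but they need a sprinkling much larger than $n^{-1/4}$ or a distance much larger than $\sqrt n$. Our argument can afford neither.

\section{Proofs}\label{sec proofs}

We prove Theorem \ref{thm main} in Subsection \ref{sec proof main} and Theorem \ref{thm singular} in Subsection \ref{sec proof singular}. The decoupling inequalities are proved in Subsections \ref{sec proof time} and \ref{sec proof space}, independently of the rest. Three standard facts are used throughout. We write $\nabla$ for the discrete gradient.

First, if $D$ is the largest displacement of a given label up to time $Rn$, then
\begin{equation}\label{eq label}
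\bE\big[e^{\lambda D/\sqrt n}\big]\le C(\lambda,R)\qquad\text{for all }\lambda>0,\ n\geq 1.
\end{equation}
In particular, the expected number of labels that visit $[-\ell,\ell]$ up to time $n$ is at most $C(\ell+\sqrt n)$. For $t\ge1$ we also have $\norm{\nabla p_t}_2^2\le Ct^{-3/2}$ and $\sum_y(1+y^2/t)|\nabla p_t(y)|\le Ct^{-1/2}$.

Second, let $f\in\ell^1(\bZ)$. Bounding the quadratic variation of the martingale $\sum_x(p_{t-s}*f)(x)\eta_s(x)$, $s\le t$, gives for every $\eta$
\begin{equation}\label{eq variance}
\Var_\eta\Big(\sum_xf(x)\eta_t(x)\Big)\le\gamma\int_0^t\norm{\nabla p_s*f}_2^2\,ds\le\min\big(\norm f_2^2,\ \gamma t\norm{\nabla f}_2^2\big).
\end{equation}

Third, for $a\in\ell^2(\bZ)$ let $\bP^a$ be the law when $\eta_0$ is drawn from the product measure with densities $\rho+a(x)$. This measure has density $\Pi_a(\eta):=\prod_x\big(1+a(x)(\eta(x)-\rho)/\chi\big)$ with respect to $\nu$, and
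\begin{equation}\label{eq tilt}
\int\Pi_a^2\,d\nu=\prod_x\big(1+a(x)^2/\chi\big)\le e^{\norm a_2^2/\chi}.
\end{equation}
So events of small $\bP$-probability have small $\bP^a$-probability, uniformly for bounded $\norm a_2$. This applies to $\nu^{\pm b,n}$ for fixed $b$.

\subsection{Proof of Theorem \ref{thm main}}\label{sec proof main}

\emph{Throughout this subsection we assume that \eqref{eq rescaled} converges to a continuous process $Z$ with stationary increments and $\sigma^2:=E[Z_1^2]\in(0,\infty)$.} As a scaling limit, $Z_t$ has the law of $\sqrt tZ_1$. Together with stationarity of the increments, this shows that $Z$ is centred and that $Z_1$ and $Z_2-Z_1$ are uncorrelated.

\subsubsection{The walker does not feel density fluctuations}

\begin{lem}\label{lem indep}
We have $m_n=o(\sqrt n)$, and $(\hX_n,X_n)/\sqrt n$ converges to a pair of independent copies of $Z_1$.
\end{lem}

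\begin{proof}
By \eqref{eq identity}, $\hX_n-X_n+\epsilon$ has the same law as $\epsilon(2X_n-X_{2n}-1)$, where $\epsilon$ is an independent fair sign. The first variable is tight on the scale $\sqrt n$. Hence $c_n:=(m_{2n}-2m_n)/\sqrt n$ is bounded. Take a subsequence along which $c_n\to c_*$ and $(\hX_n-m_n,X_n-m_n)/\sqrt n$ converges to $(A,A')$. Both $A$ and $A'$ have the law of $Z_1$, and
\[
2\sigma^2-2\Cov(A,A')=E[(A-A')^2]=E[(2Z_1-Z_2-c_*)^2]=2\sigma^2+c_*^2 .
\]
Given $\eta_0$, the variables $\hX_n$ and $X_n$ are independent, and their conditional laws increase with $\eta_0$. Harris' inequality for $\nu$ gives, in the limit,
\[
P(A>z,A'>z')-P(A>z)P(A'>z')\ge0\qquad\text{for all }z,z'.
\]
By Hoeffding's formula, the integral of the left side over $\bR^2$ is $\Cov(A,A')=-c_*^2/2$. Thus $c_*=0$, and $A$ and $A'$ are independent. In particular $c_n\to0$. Since $m_k=o(k)$,
\[
m_n=-\sum_{k\ge0}2^{-k-1}(m_{2^{k+1}n}-2m_{2^kn})=o(\sqrt n).\qedhere
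\]
\end{proof}

From now on we may take $m_k=0$.

\begin{lem}\label{lem insensitive}
Fix $b,R>0$ and let $x_n=O(\sqrt n)$. Couple $\nu^{-b,n}$, $\nu$ and $\nu^{+b,n}$ monotonically, and use the same clocks and uniform variables. Let $X^-\le X^0\le X^+$ be the three walkers from $(x_n,0)$. Then $\max_{k\le Rn}(X^+_k-X^-_k)/\sqrt n\to0$ in probability.
\end{lem}

\begin{proof}
We compare $X^+$ with $X^0$. The argument for $X^-$ is the same with signs reversed. By \eqref{eq tilt} the rescaled paths are tight with continuous limits, so it suffices to consider one time $\lfloor tn\rfloor$. After translating, renaming $n$ and enlarging $b$, we may assume that $x_n=0$ and $t=1$. Fix a strictly increasing Lipschitz function $\psi\colon\bR\to(0,1)$. As the walkers are ordered and tight, it is enough to show that
\begin{equation}\label{eq goal}
\limsup_{n\to\infty}\big(\bE\psi(X^+_n/\sqrt n)-\bE\psi(X_n/\sqrt n)\big)\le0 .
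\end{equation}

\emph{Step 1: many sites have little influence.} Let $f_n(\eta):=\bE_\eta\psi(X_n/\sqrt n)$ and
\[
\hat f_n(\eta):=\bE[\psi(\hX_n/\sqrt n)\mid\eta_0=\eta]=(P_1f_n)(\eta(1-\cdot)).
\]
Both functions are increasing, and $\Cov_\nu(f_n,\hat f_n)\to0$ by Lemma \ref{lem indep}. Put $I_n(x):=\Cov_\nu(f_n,\eta(x))\ge0$. Then
\[
\Cov_\nu(\hat f_n,\eta(x))=(p_1*I_n)(1-x)\ge p_1(1)I_n(-x).
\]
We use a qualitative form of Talagrand's correlation inequality \cite{Tal}, proved by the interpolation argument of \cite{DNS}. For finite $A\subset\bZ$ let $\xi_A:=\prod_{x\in A}\chi^{-1/2}(\eta(x)-\rho)$, and set
\[
\Phi_n(r):=\sum_{A\ne\emptyset}r^{|A|}\langle f_n,\xi_A\rangle_\nu\langle\hat f_n,\xi_A\rangle_\nu .
\]
This function is analytic and bounded by $1$ in the unit disc. For $r\in[0,1)$ we have $\Phi_n'(r)=\chi\sum_x\langle\partial_xf_n,T_r\partial_x\hat f_n\rangle_\nu\ge0$. Here $\partial_x$ is the difference between the values at $\eta(x)=1$ and $\eta(x)=0$, and $T_r$ resamples each coordinate with probability $1-r$. So $0\le\Phi_n\le\Phi_n(1)\to0$ on $[0,1]$, and Vitali's theorem gives $\Phi_n'(0)\to0$. Consequently $\sum_xI_n(x)I_n(-x)\to0$. The set
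\[
D_n:=\{x: |x|\le\sqrt n,\ I_n(x)\le I_n(-x)\}
\]
therefore satisfies $|D_n|\ge\sqrt n$ and $\sum_{x\in D_n}I_n(x)^2\to0$.

\emph{Step 2: adding particles on $D_n$ has no effect.} Let $N:=|D_n|^{-1/2}\sum_{x\in D_n}(\eta(x)-\rho)$, and let $N'$ be an independent copy. The conditional expectation $u_n(N)$ of $f_n$ given $N$ is non-decreasing in $N$. By Step 1 and Cauchy--Schwarz,
\[
E\big[|u_n(N)-u_n(N')|\,|N-N'|\big]=2\Cov_\nu(f_n,N)\to0 .
\]
Since $N-N'$ is asymptotically normal and $u_n$ is bounded, $\Var u_n(N)\to0$. Fix $b'>0$ and put $a:=b'n^{-1/4}\ind_{D_n}$. The density $\Pi_a$ is a function of $N$ and is bounded in $L^2$. Hence
\begin{equation}\label{eq noeffect}
\bE^a\psi(X_n/\sqrt n)-\bE\psi(X_n/\sqrt n)\to0 .
\end{equation}

\emph{Step 3: the added particles spread out.} Fix $\delta\in(0,1)$, and let $m:=\lfloor\delta n\rfloor$ and $a':=p_m*a$. We claim that
\begin{equation}\label{eq spread}
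\norm{P_m\Pi_a-\Pi_{a'}}_{L^2(\nu)}\to0 .
\end{equation}
Let $\tau_t(x)$ be the position at time $t$ of label $x$, and let $h\in\{a,a'\}$. Conditioning on the clocks gives
\[
\langle P_t\Pi_a,\Pi_h\rangle_\nu=\bE\prod_x\big(1+a(x)h(\tau_t(x))/\chi\big).
\]
The sum $\sum_xa(x)h(\tau_t(x))$ is bounded, has non-negative terms of size $O(n^{-1/2})$, and has mean $\langle a,p_t*h\rangle$. Its variance is $O(n^{-1/2})$, by \eqref{eq variance} with $\eta=\ind_{D_n}$. Thus $\langle P_t\Pi_a,\Pi_h\rangle_\nu=\exp(\langle a,p_t*h\rangle/\chi)+o(1)$. By reversibility and \eqref{eq tilt}, each of $\norm{P_m\Pi_a}^2$, $\langle P_m\Pi_a,\Pi_{a'}\rangle_\nu$ and $\norm{\Pi_{a'}}^2$ equals $\exp(\norm{a'}_2^2/\chi)+o(1)$. This proves \eqref{eq spread}.

\emph{Step 4: conclusion.} Let $y:=\delta^{1/4}\sqrt n$, rounded. By the local limit theorem and $|D_n|\ge\sqrt n$, we can choose $b'=b'(b,\delta)$ so that $a'\ge bn^{-1/4}$ on $[-y-b\sqrt n,-y+b\sqrt n]$ for large $n$. Under $\bP^a$, the configuration $\eta_m$ has density $P_m\Pi_a$. We have $X_n\ge X_n^{-y,m}$ unless $X_m<-y$, and this event is less likely under $\bP^a$ than under $\bP$. By \eqref{eq spread} and monotonicity,
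\[
\bE^a\psi(X_n/\sqrt n)\ge\bE\psi\big((X^+_{n-m}-y)/\sqrt n\big)-\bP(X_m<-y)-o(1).
\]
Insert \eqref{eq noeffect}, after which $b'$ no longer appears. Let $n\to\infty$ and then $\delta\to0$. Since $X_m$ is of order $\sqrt{\delta n}$ and the rescaled paths of $X^+$ have continuous limits, \eqref{eq goal} follows.
\end{proof}

\begin{lem}\label{lem memory}
Let $\norm{\eta^n-\rho}_{(n)}$ be bounded and let $x_n,x_n'=O(\sqrt n)$. Then the L\'evy--Prokhorov distance between the laws of
\[
n^{-1/2}\big(X^{x_n,3n}_{3n+\lfloor nt\rfloor},\,X^{x'_n,3n}_{3n+\lfloor nt\rfloor}\big)_{t\ge0}
\]
under $\bP_{\eta^n}$ and under $\bP$ tends to $0$.
\end{lem}

\begin{proof}
Fix a time horizon and $\kappa>0$. Use the coupling of Theorem \ref{thm time}, with the same uniform variables in the three environments. By Lemma \ref{lem insensitive}, the pairs of walkers in $\eta^-$ and in $\eta^+$ both have asymptotically the equilibrium law, whatever $b$ is. So we can choose $R$, before choosing $b$, such that all four stay in $[-R\sqrt n,R\sqrt n]$ up to the horizon with probability at least $1-\kappa$. Then, with probability at least $1-2\kappa$, each walker under $\bP_{\eta^n}$ lies between its two counterparts. Now let $\kappa\to0$ slowly with $n$. In any limit, the lower and the upper pair are ordered and have the same law, so they coincide.
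\end{proof}

\subsubsection{Two walkers separate easily}

\begin{lem}\label{lem pair}
There is $c_0\in(0,1)$ with the following property. Let $x_n/\sqrt n\to\varepsilon\in(0,1/4]$, and let $(V,V')$ be a subsequential limit of $(X^{-x_n,0}_{\lfloor n\cdot\rfloor},X^{x_n,0}_{\lfloor n\cdot\rfloor})/\sqrt n$ under $\bP$. Then
\[
P\big(|V|,|V'|<4\text{ on }[0,1],\ \ V<-2\text{ and }V'>2\text{ on }[\tfrac18,1]\big)\ge c_0\varepsilon .
\]
\end{lem}

\begin{proof}
We show that, until they meet, $V$ and $V'$ are independent Brownian motions. Let $(\cG_s)$ be their joint filtration. Fix $s<t$, and write $\Delta$ and $\Delta'$ for their increments over $[s,t]$.

Let $\delta>0$ and $n':=\lfloor\delta n\rfloor$. At time $\lfloor sn\rfloor+3n'$ start two new walkers, each at distance $\delta^{1/4}\sqrt n$ to the right of the position of one original walker at time $\lfloor sn\rfloor$. They bound the original walkers from above, except with a probability that vanishes as $n\to\infty$ and then $\delta\to0$. Starting them to the left gives lower bounds. The variables $\norm{\eta_{\lfloor sn\rfloor}-\rho}_{(n')}$ are tight. So by Lemma \ref{lem memory} the conditional law of the new walkers given $\cF_{\lfloor sn\rfloor}$ is asymptotically that of two walkers started from the same points in equilibrium. Letting $n\to\infty$ and then $\delta\to0$ yields two facts.
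\begin{enumerate}
\item[(i)] Given $\cG_s$, each of $\Delta$ and $\Delta'$ has the law of $\sqrt{t-s}\,Z_1$.
\item[(ii)] For every $\kappa>0$ there is $a$, not depending on $s$ and $t$, such that for all $z,z'$
\[
|\Cov(\ind_{\Delta>z},\ind_{\Delta'>z'}\mid\cG_s)|\le\kappa\qquad\text{on }\{V'_s-V_s>a\sqrt{t-s}\}.
\]
\end{enumerate}
For (ii) we also use Theorem \ref{thm space}. To apply it, let each new walker treat all arrows further than $\frac a4\sqrt{(t-s)n}$ from its starting point as $+1$. This preserves monotonicity, and for large $a$ it is unlikely to change the path.

By (i), $V$ and $V'$ are continuous $(\cG_s)$-martingales with quadratic variation $\sigma^2s$. Put $u(z):=\min(P(Z_1>z),P(Z_1\le z))$. On the event in (ii), Hoeffding's formula gives
\[
|E[\Delta\Delta'\mid\cG_s]|\le(t-s)\iint\min(\kappa,u(z),u(z'))\,dz\,dz' .
\]
The integral tends to $0$ with $\kappa$, because $E[Z_1^2]<\infty$. The cross variation $\langle V,V'\rangle$ is Lipschitz. Letting $t\downarrow s$ shows that its derivative vanishes for almost every $s$ with $V_s<V'_s$. L\'evy's characterisation now proves the claim.

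For two such Brownian motions started from $\mp\varepsilon$, the difference reaches $1$ before hitting $0$ and before time $1/16$ with probability at least $c\varepsilon$. The sum is independent of the difference, and stays in $[-1,1]$ up to time $1/16$ with positive probability. From there, the event in the lemma occurs without a meeting with probability bounded below.
\end{proof}

We now chain this estimate over all scales. Call $\eta$ \emph{$(b,N)$-flat} if $|\sum_{u=1}^x(\eta(\pm u)-\rho)|\le b\sqrt x$ for both signs and all $1\le x\le N$.

\begin{lem}\label{lem arms}
For every $\beta>0$ there is an even integer $M$ such that, for every $b$, the following holds for some $c>0$ and all large $K$. Let $L:=M^K$ and $N:=L^2$, and let $\eta$ be $(b,N)$-flat. Then, with $\bP_\eta$-probability at least $cL^{-1-\beta}$,
\begin{equation}\label{eq arms}
X^{-1,1}_t<-2L\quad\text{and}\quad X^{1,1}_t>2L\qquad\text{for all }N/4\le t\le3N/4,
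\end{equation}
and this remains true after any change of the arrows outside $[-5L,5L]$.
\end{lem}

\begin{proof}
Choose an even $M\ge4$ such that $q:=c_0/(2M)$ satisfies $q/2\ge M^{-1-\beta}$, and let $\kappa:=q^2/8$. Choose $\delta<1/12$ with $P(\sup_{t\le3\delta}|Z_t|\ge1)<\kappa/2$. Put
\[
L_k:=M^k,\qquad T_k:=L_k^2,\qquad n_k:=\lfloor\delta T_k\rfloor,\qquad T_k':=T_k-3n_k .
\]
We use these scales for $k\ge k_0$, where $k_0$ is large and does not depend on $K$. We set $T'_{k_0-1}:=0$.

\emph{Step 1: the environment stays regular.} Let $\zeta_i:=\eta_{T_i'}-p_{T_i'-T_{i-1}'}*\eta_{T_{i-1}'}$. Then
\begin{equation}\label{eq duhamel}
\eta_{T_k'}-\rho=p_{T_k'}*(\eta-\rho)+\sum_{i=k_0}^kp_{T_k'-T_i'}*\zeta_i .
\end{equation}
By flatness, $\eta-\rho=\nabla h$ with $|h(y)|\le1+b\sqrt{|y|}+y^2/N$. Summation by parts gives
\[
|p_t*(\eta-\rho)(x)|\le C(1+b)t^{-1/4}(1+x^2/t),\qquad1\le t\le N .
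\]
So for $k\le K$ the first term in \eqref{eq duhamel} has $\norm\cdot_{(n_k)}$-norm at most $C(b,\delta)$. By \eqref{eq variance},
\[
\bE_\eta\big[\norm{p_{T_k'-T_i'}*\zeta_i}_{(n_k)}\mid\cF_{T_{i-1}'}\big]\le Cn_k^{1/4}\big(T_in_k^{-3/2}\big)^{1/2}\le C(\delta)M^{i-k}.
\]
Hence $\Xi_i:=\sum_{k\ge i}2^{k-i}\norm{p_{T_k'-T_i'}*\zeta_i}_{(n_k)}$ has conditional mean at most $2C(\delta)$. The event $G_i:=\{\Xi_i\le2C(\delta)/\kappa\}$ belongs to $\cF_{T_i'}$ and satisfies $\bP_\eta(G_i^c\mid\cF_{T_{i-1}'})\le\kappa$. On $G_{k_0}\cap\dots\cap G_k$ we have $\norm{\eta_{T_k'}-\rho}_{(n_k)}\le B$, where $B$ does not depend on $k_0$, $k$ or $K$.

\emph{Step 2: one scale.} Let $X^{k,\pm}$ be the walkers from $(\pm L_k,T_k)$. Define, with both signs required,
\begin{align*}
S_k&:=\big\{|X^{k,\pm}|<4L_{k+1}\text{ on }[T_k,T_{k+1}'],\ \ \pm X^{k,\pm}>2L_{k+1}\text{ on }[T_{k+1}/4,T'_{k+1}]\big\},\\
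H_k&:=\big\{|X^{k,\pm}_t-X^{k,\pm}_{T'_{k+1}}|<L_{k+1}\text{ for }t\in[T'_{k+1},T_{k+1}]\big\}.
\end{align*}
Apply Lemma \ref{lem memory} at time $T_k'$ with $n=n_k$, and Lemma \ref{lem pair} with $\varepsilon=1/M$. The event in Lemma \ref{lem pair} is open in path space. So if $k_0$ is large, then for $k_0\le k\le K$
\[
\bP_\eta(S_k\mid\cF_{T_k'})\ge q\quad\text{and}\quad\bP_\eta(H_k^c\mid\cF_{T_k'})\le\kappa\qquad\text{on }G_{k_0}\cap\dots\cap G_k .
\]

\emph{Step 3: all scales.} With all indices starting at $k_0$, let
\[
E_k:=\bigcap_{i\le k}G_i\cap\bigcap_{i\le k-1}S_i\cap\bigcap_{i\le k-2}H_i\ \in\cF_{T'_k},\qquad e_k:=\bP_\eta(E_k).
\]
Then $e_{k_0}\ge1-\kappa$ and $e_{k_0+1}\ge(q-\kappa)e_{k_0}$. For $k>k_0$ we have $E_{k+1}=E_k\cap G_{k+1}\cap S_k\cap H_{k-1}$ and $E_k\subset E_{k-1}$. Therefore
\[
e_{k+1}\ge(q-\kappa)e_k-\kappa e_{k-1}.
\]
Since $\kappa=q^2/8$, induction gives $e_{k+1}\ge(q/2)e_k$. Hence $e_K\ge cL^{-1-\beta}$.

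Finally, require that $U_{t,t}\le p_\circ$ and $U_{-t,t}>p_\bullet$ for $1\le t<T_{k_0}$. This event is independent of $E_K$, and its probability is positive and does not depend on $K$. It brings the walkers $X^{\pm1,1}$ beyond $\pm L_{k_0}$ at time $T_{k_0}$. On $E_K$ they are then pushed outwards by $X^{k_0,\pm},\dots,X^{K-1,\pm}$ in turn, which gives \eqref{eq arms}. Only arrows in $[-5L,5L]$ have been used.
\end{proof}

\subsubsection{The contradiction}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $\beta:=1/10$. Under $\nu$, Kolmogorov's inequality shows that the partial sums of $\eta-\rho$ along the block $(2^{j-1},2^j]$ are bounded by $\frac b52^{j/2}$ with probability at least $1-25b^{-2}$. These events are independent. If they hold for all $0\le j\le\lceil\log_2N\rceil$ on both sides of the origin, then $\eta$ is $(b,N)$-flat. So we can fix $b$ such that $\eta$ is $(b,L^2)$-flat with probability at least $cL^{-\beta}$.

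Take $L$ and $N=L^2$ as in Lemma \ref{lem arms}. Replace the arrows outside $[-6L,6L]$ by $+1$, and let $F$ be the indicator of $\{X_N>0\}$ in this modified field. It is increasing, so all terms on the left of \eqref{eq russo} are non-negative. The right side of \eqref{eq russo} is at most $CL^{1/2}$.

Let $x+s$ be even, with $|x|\le L$ and $N/3\le s\le2N/3$. By \eqref{eq noncrossing}, $\partial_{x,s}F=1$ if, in the modified field,
\begin{itemize}
\item the dual walkers from $(x\pm1,s)$ are on opposite sides of $0$ at time $0$, and
\item the walkers from $(x\pm1,s+1)$ are on opposite sides of $0$ at time $N$.
\end{itemize}
Under $\bP^{x,s}$ these two events are independent given $\eta_s$ off $x$. Suppose that $\theta_x\eta_s$ is $(b,N)$-flat. This property is invariant under reflection and does not involve the site $x$. By Lemma \ref{lem arms}, the second event has conditional probability at least $cL^{-1-\beta}$. So has the first, by the same lemma for the field rotated about $(x,s)$. Hence $\bE^{x,s}[\partial_{x,s}F]\ge cL^{-2-3\beta}$.

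There are at least $cL^3$ such points $(x,s)$. Lemma \ref{lem russo} now gives $cL^{7/10}\le CL^{1/2}$, which is false for large $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm singular}}\label{sec proof singular}

If $\eta_0^{EP}$ has density $u$ with respect to $\nu$, then $\eta_1^{EP}$ has density
\[
\cK u:=P_1\big[(\alpha u)\circ\theta_{-1}+((1-\alpha)u)\circ\theta_1\big],\qquad\alpha(\eta):=p_\circ+(p_\bullet-p_\circ)\eta(0).
\]
The operator $\cK$ is positive, preserves integrals, and satisfies $\norm{\cK u}_\infty\le2\norm u_\infty$. Put $g_n:=\cK^n1$. By translation invariance, $g_n(\eta)$ is the expected number of walkers from time $-n$ that arrive at $(0,0)$, given $\eta_0=\eta$. By \eqref{eq noncrossing}, the number of these walkers is $\frac12(Y^{1,0}_{-n}-Y^{-1,0}_{-n})$. Rotating about the origin and writing $\check\eta:=\eta(-\cdot)$, we get
\begin{equation}\label{eq gap}
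\bE_\eta\big[X^{1,1}_{n+1}-X^{-1,1}_{n+1}\big]=2g_n(\check\eta).
\end{equation}

\begin{lem}\label{lem exact}
If $u\in L^1(\nu)$ has mean zero, then $\norm{\cK^nu}_1\to0$.
\end{lem}

\begin{proof}
Since $\theta_2$ is ergodic, it suffices to consider $u=w-w\circ\theta_{-2}$ with $w$ bounded. The two terms describe walkers started from $0$ and from $2$ in the same environment. So $\norm{\cK^nu}_1\le2\norm w_\infty d_n$, where $d_n:=\bP(X^{0,0}_n\ne X^{2,0}_n)$ is non-increasing.

Start a walker from every even site. The occupied sites at time $n$ have density $d_n/2$. Suppose that $d_n\ge d>0$ for all $n$. Then the occupied sites with another occupied site at most $4/d$ to their right have density at least $d/4$. In any environment, such a pair merges within $\lceil2/d\rceil$ steps with probability at least $c(d)$. So $d_n$ drops by a fixed amount every $\lceil2/d\rceil$ steps, which is impossible.
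\end{proof}

\begin{proof}[Proof of Theorem \ref{thm singular}]
It suffices to show that $\cK$ fixes no probability density. Indeed, every non-negative $u\in L^1$ with $\cK u\le u$ then vanishes, because $\cK$ preserves integrals. This applies to the density of the absolutely continuous part of an invariant law, and gives the first assertion. For the second, take any subsequence along which $g_n\wedge k$ converges weakly in $L^2$ to some $u_k$, for every integer $k\geq1$. We have $\cK(g_n\wedge k)\le g_{n+1}\wedge2k$, and $\norm{g_{n+1}-g_n}_1\to0$ by Lemma \ref{lem exact}. So $\cK u_k\le u_{2k}$, and $u:=\sup_ku_k$ vanishes. Hence $\int(g_n\wedge1)\,d\nu\to0$.

Suppose, then, that $g=\cK g$ is a probability density. By Lemma \ref{lem exact}, $g_n\to g$ in $L^1$. Also $g\ge c^n(P_ng)\circ\theta_n$, and $P_ng\to1$ in $L^1$ because $\nu$ is reversible and ergodic for the exclusion process. Hence $g>0$ almost surely. We show that the walk is then superdiffusive, and also that it cannot be.

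\emph{Step 1: tails.} Let $X_n^*:=\max_{k\le n}|X_k|$. Let $L_n$ be the least integer $\ell\ge n^{0.55}$ with $\bP(X_n^*>\ell)\le1/2$. For $j\in\bZ$, consider the event that
\begin{itemize}
\item the walker from $(6jL_n,0)$ stays within distance $L_n$ of $6jL_n$ up to time $n$, and
\item every label that is within distance $L_n$ of $6jL_n$ at an integer time $k\le n$ was within distance $2L_n$ of it throughout $[0,k]$.
\end{itemize}
These events depend on disjoint sets of clocks, colours and uniform variables. For large $n$ each has probability at least $1/3$, since $L_n\ge n^{0.55}$. Each of them blocks $X$. Therefore
\begin{equation}\label{eq tails}
\bP(X_n^*>7kL_n)\le2(2/3)^k,\qquad k\ge1 .
\end{equation}

\emph{Step 2: $L_n/n^{0.6}$ is unbounded.} Let $\eta^1$ and $\eta^0$ denote $\eta$ with the origin occupied and empty. By \eqref{eq gap} and the description of $g_s$ above it,
\[
\sum_x\bE^{x,s}[\partial_{x,s}X_n]=2\int g_s(\eta^1)\,g_{n-s-1}(\check\eta^0)\,d\nu .
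\]
This is bounded below when $s$ and $n-s$ are large, because $g_s\to g>0$ in probability. So Lemma \ref{lem russo} gives $\sum_y\Cov(X_n,\eta_0(y))\ge cn$ for large $n$.

Suppose that $L_n\le Cn^{0.6}$, and replace the arrows outside $[-n^{0.7},n^{0.7}]$ by $+1$. By \eqref{eq tails}, this changes $X_n$ with stretched exponentially small probability. As only $O(n^2)$ labels are involved, the sum of covariances changes by $o(1)$. The upper bound in \eqref{eq russo} then gives $cn\le Cn^{0.6}n^{0.35}$, a contradiction.

\emph{Step 3: the mean $\mu_n(\eta):=\bE_\eta X_n$ satisfies $\norm{\mu_n}_1=o(L_n)$.} Let $\bar\mu_n(\eta):=\bE_\eta[X^{1,1}_n-1]$. By symmetry it has mean zero, and by \eqref{eq gap}
\[
\bar\mu_n(\eta)-\bar\mu_n(\theta_{-2}\eta)=2g_{n-1}(\check\eta)-2 .
\]
Conditioning on the first step shows that $\norm{\mu_n-\bar\mu_n}_1\le C$. Fix $k$. Since $g_n\to g$ in $L^1$, the ergodic theorem gives $\norm{\bar\mu_n\circ\theta_{4kL_n}-\bar\mu_n}_1=o(L_n)$.

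Let $\mu_n'$ be the conditional expectation of $\bar\mu_n$ given $\eta$ on $[-kL_n,kL_n]$. Resampling the other coordinates affects the walker only if it leaves $[-kL_n/2,kL_n/2]$ or a resampled label enters this interval. So by \eqref{eq label}, \eqref{eq tails} and Cauchy--Schwarz, $\norm{\bar\mu_n-\mu_n'}_1\le(Ce^{-ck}+o(1))L_n$. The variables $\mu'_n$ and $\mu'_n\circ\theta_{4kL_n}$ are independent and centred. Hence
\[
\norm{\mu_n'}_1\le\norm{\mu_n'\circ\theta_{4kL_n}-\mu_n'}_1\le(Ce^{-ck}+o(1))L_n .
\]
Letting $k\to\infty$ proves the claim.

\emph{Step 4: conclusion.} By Step 2 there are arbitrarily large $T$ with $L_T\ge T^{0.6}$ and $L_T/T^{0.6}\ge L_n/n^{0.6}$ for all $n\le T$. Fix a large $K$, and put $n:=\lceil T/K\rceil$ and $\ell:=2\lceil K^{-0.6}L_T\rceil\ge L_n$. For $0\le j<K$, start walkers at time $jn$ from a grid of mesh $\ell$ covering $[-L_T,L_T]$. Let $R_j$ be $\ell$ plus their largest displacement within $n$ steps. By \eqref{eq tails},
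\[
\sum_{j<K}\bE R_j^2\le CK\ell^2\log^2K\le CK^{-0.2}(\log^2K)\,L_T^2 .
\]
If $|X_{jn}|\le L_T$, then $X$ moves by at most $R_j$ during $[jn,(j+1)n]$. Write
\[
\ind_{|X_{jn}|\le L_T}(X_{(j+1)n}-X_{jn})=\Delta_j+\ind_{|X_{jn}|\le L_T}\,\mu_n(\eta^{EP}_{jn}).
\]
The $\Delta_j$ are martingale differences with $\bE\Delta_j^2\le\bE R_j^2$. For fixed $K$, the last term is $o(L_T)$ in probability, by Step 3 and the uniform integrability of the densities $g_{jn}$. Take $K$ and then $T$ large. By Doob's inequality, with probability at least $3/4$, all $R_j$ and all partial sums of the left side are bounded by $L_T/3$. On this event all the indicators equal $1$, by induction, and $X_T^*\le2L_T/3$. This contradicts the minimality of $L_T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm time}}\label{sec proof time}

\begin{proof}
We construct $\eta^+$. The process $\eta^-$ is obtained by exchanging particles and holes, and the two couplings are then glued along $(\eta_t)$. Let $W(x):=e^{-|x|/\sqrt n}$. By \eqref{eq label}, $p_t*W\le CW$ for $t\le2n$. Hence
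\begin{equation}\label{eq profile}
\sum_xW(x)\,|\bE_\eta\eta_t(x)-\rho|\le CBn^{1/4},\qquad n\le t\le3n .
\end{equation}

\emph{The coupling.} Let $\zeta_0\sim\nu$. Each edge rings at rate $2\gamma$ and tosses a fair coin. The process $\zeta$ and its labels make an exchange on heads. Unless stated otherwise, so does $\eta$. Call $x$ \emph{negative} if $\eta(x)>\zeta(x)$, and \emph{positive} if $\eta(x)<\zeta(x)$. Let $w:=\sum_{x\text{ negative}}W(x)$.

A \emph{round} with parameters $\ell\le\sqrt n$ and $\tau\le n$ goes as follows. Divide $\bZ$ into blocks of length $\ell$. In each block, match as many negative sites as possible with distinct positive ones. Then run the dynamics for time $\tau$, letting the discrepancies travel with the labels. When the edge joining a matched pair rings, $\eta$ uses the opposite coin, and both discrepancies disappear. No discrepancy is created, and both marginal dynamics are correct.

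Until it disappears, the distance within a matched pair is a simple random walk. So the pair survives with probability at most $C\ell/\sqrt\tau$. Let $w^u$ be the weight of the unmatched negative sites, and $w'$ the value of $w$ after the round. By Cauchy--Schwarz and \eqref{eq label},
\begin{equation}\label{eq round}
E[w'\mid\text{the past up to the matching}]\le C_1(\ell^2/\tau)^{1/4}w+C_1w^u .
\end{equation}

\emph{Phase 1: reducing $w$ to order $n^{1/4}$.} Choose $A\ge1$ with $C_1A^{-1/4}\le1/2$. Starting at time $n$, perform rounds with $\ell=2^i$ and $\tau=A4^i$, for $i=0,1,\dots$, as long as they end by time $2n$. A block $Q$ contains at most $|\sum_{x\in Q}(\eta_t(x)-\zeta_t(x))|$ unmatched negative sites. By \eqref{eq variance} and \eqref{eq profile}, in round $i$
\[
Ew^u\le C\sqrt n\,2^{-i/2}+CBn^{1/4}\le C(1+B)\sqrt n\,2^{-i/2}.
\]
Initially $w\le C\sqrt n$, and the last round has $2^i\ge c\sqrt n$. Iterating \eqref{eq round} gives $Ew\le C_2n^{1/4}$ at the end of this phase, with $C_2=C_2(B)$.

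\emph{Phase 2: removing the rest.} Perform rounds $j=1,\dots,J:=\lfloor(\log n)^{2/3}\rfloor$ with
\[
\ell_j:=\lfloor a4^{-j}\sqrt n\rfloor=n^{1/2-o(1)},\qquad\tau_j:=2^{-j}n,
\]
where $a\in(0,1)$ satisfies $C_1\sqrt a\le1/16$. These rounds end by time $3n$. Let $\Lambda:=\{x:W(x)\ge n^{-1/8}\}$, and let $b_1\ge1$ be chosen below. Just before round $j$, set $\zeta(x):=1$ for all $x\notin\Lambda$, and do the same for each $x\in\Lambda$ independently with probability $b_12^{-j}n^{-1/4}/W(x)$.

Call a round \emph{complete} if all negative sites are matched. Let $w_j$ be the value of $w$ before the $j$th sprinkling, and $w_{J+1}$ its final value. Let $\mathcal C_j$ be the event that rounds $1,\dots,j-1$ are complete. By \eqref{eq round},
\begin{equation}\label{eq decay}
E[w_j\ind_{\mathcal C_j}]\le C_2n^{1/4}16^{-(j-1)}2^{-3j(j-1)/8}.
\end{equation}
Let $\lambda>0$. Outside an event of probability $16C_2/\lambda$, we have $w_j\ind_{\mathcal C_j}\le\lambda8^{-j}n^{1/4}$ for all $j$. For each block $Q$ of round $j$ that meets $\Lambda$, fix $x_Q\in Q\cap\Lambda$. On $\mathcal C_j$, the block then contains at most
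\[
3\lambda8^{-j}n^{1/4}/W(x_Q)
\]
negative sites.

By \eqref{eq profile}, the expected number of holes of $\eta$ in $Q$ is $(1-\rho)\ell_j+O(n^{3/8})$. By \eqref{eq variance}, its variance is at most $\ell_j$. Every hole that is sprinkled is positive afterwards. Two applications of Chebyshev's inequality show that $Q$ then contains at least
\[
c\,a\,b_18^{-j}n^{1/4}/W(x_Q)
\]
positive sites, except with probability $n^{-1/4+o(1)}$. There are only $n^{o(1)}$ such blocks in all rounds together. So if we choose $\lambda$ and then $b_1$ large, all rounds are complete with probability at least $1-\kappa/8$.

By \eqref{eq decay}, $w_{J+1}\ind_{\mathcal C_{J+1}}<n^{-1/8}$ with probability tending to $1$. If this holds and all rounds are complete, no negative site is left in $\Lambda$. Fill $\Lambda^c$ once more. For large $n$ we now have $\eta_t\le\zeta_t$ for all $t\ge3n$, with probability at least $1-\kappa/4$.

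\emph{Replacing $\zeta$ by $\eta^+$.} Condition on all rings and coins. The sprinklings took place at deterministic times and ignored the colours. So from time $3n$ on, the labels of $\zeta$ have independent colours, and label $y$ has colour $1$ with probability $\rho+e_y$, where
\[
0\le e_y\le b_1n^{-1/4}e^{2D_y/\sqrt n}.
\]
Here $D_y$ is the largest distance of the label from the origin up to time $3n$. (The bound exceeds $1$ if the label ever leaves $\Lambda$.)

Call $y$ \emph{far} if $b_1e^{2D_y/\sqrt n}>b$. Let $\zeta'$ be the process in which $e_y$ is replaced by $0$ for the far labels. Consider the labels that visit $[-R\sqrt n,R\sqrt n]$ by time $(R+3)n$. The relative entropy of their colours in $\zeta$ with respect to those in $\zeta'$ is at most $\chi^{-1}\sum e_y^2$, summed over the far ones among them. By \eqref{eq label}, the expectation of this sum tends to $0$ as $b\to\infty$, uniformly in $n$. By Pinsker's inequality, for large $b$ we can make $\zeta$ and $\zeta'$ agree on these labels with probability at least $1-\kappa/4$.

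Finally, for large $b$, a label that is not far lies in $[-b\sqrt n,b\sqrt n]$ at time $3n$ and has $e_y\le bn^{-1/4}$. So we can add particles to $\zeta'_{3n}$ to obtain a configuration $\eta^+_0$ whose conditional law is exactly $\nu^{+b,n}$. It is then independent of the rings and coins, and we let it evolve with them.
\end{proof}

\subsection{Proof of Theorem \ref{thm space}}\label{sec proof space}

\begin{proof}
We use the basic coupling \cite[Chapter VIII]{Lig}. Each directed edge rings at rate $\gamma$, and a particle then jumps along it if it can. Let $J_t(x)$ be the net current of $\eta$ across $\{x,x+1\}$ up to time $t$. Peligrad and Sethuraman \cite[Theorem 3.1]{PS} proved that in equilibrium $n^{-1/4}J_{nt}(0)$, $t\in[0,1]$, is tight in the uniform topology.

Let $y:=\lfloor a\sqrt n\rfloor$. Define a second exclusion process $\eta^R$, with currents $J^R$, as follows. It uses the clocks of $\eta$ on the edges inside $[1,\infty)$, and independent clocks elsewhere. On $(-\infty,0]$ it starts from an independent sample of $\nu$. On $[1,\infty)$ it starts from $\eta_0$, with particles added independently so as to raise the density on $[1,y]$ by $a^{-3/4}n^{-1/4}$. By \eqref{eq tilt}, the law of $\eta^R$ is within total variation distance $Ca^{-1/4}$ of equilibrium. The number of added particles is $(1+o(1))a^{1/4}n^{1/4}$ in probability.

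For $x\ge0$ put
\[
H_t(x):=J_t(0)-J^R_t(0)+\sum_{u=1}^x(\eta^R_t(u)-\eta_t(u))=H_0(x)+J_t(x)-J^R_t(x),
\]
and let $h:=\sup_{t\le n}H_t(0)$. We claim that $x\mapsto\max(H_t(x),h)$ is non-decreasing for all $t\le n$. This holds at time $0$, and the value at $x=0$ is always $h$. A ring on the edge $\{x,x+1\}$ with $x\ge1$ changes only $H(x)$. After it, both configurations are sorted in the same direction on this edge. So $\eta^R-\eta$ does not have opposite signs at $x$ and $x+1$, which means that $H(x)$ lies between $H(x-1)$ and $H(x+1)$. This proves the claim.

It follows that $\eta_t\le\eta^R_t$ on $(y,\infty)$ for all $t\le n$, provided that $H_t(y)>h$ for all $t\le n$. Now $H_0(y)$ is the number of added particles. The four currents at $0$ and $y$ are tight on the scale $n^{1/4}$, up to an event of probability $Ca^{-1/4}$. So the domination holds with a probability that tends to $1$ as $n\to\infty$ and then $a\to\infty$.

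Construct $\eta^L$ in the same way from the data of $\eta$ on $(-\infty,-1]$. It is independent of $\eta^R$. For large $a$ and $n$ we obtain
\[
\bE[FG]\le E[F(\eta^L)]\,E[G(\eta^R)]+\kappa/2\le\bE F\,\bE G+\kappa .
\]
If we remove particles on the left instead of adding them, we get the same bound with $1-F$ in place of $F$. Together these give $|\Cov(F,G)|\le\kappa$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Arr} R.~Arratia. \emph{Coalescing Brownian motions on the line}. PhD thesis, University of Wisconsin, Madison, 1979.
\bibitem{AT} L.~Avena and P.~Thomann. Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures. \emph{J. Stat. Phys.} 147, 2012.
\bibitem{BHKT} R.~Baldasso, M.~Hil\'ario, D.~Kious and A.~Teixeira. Fluctuation bounds for symmetric random walks on dynamic environments via Russo--Seymour--Welsh. arXiv:2304.05771.
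\bibitem{BT} R.~Baldasso and A.~Teixeira. How can a clairvoyant particle escape the exclusion process? arXiv:1605.07575.
\bibitem{BV16} S.~A.~Bethuelsen and F.~V\"ollering. Absolute continuity and weak uniform mixing of random walk in dynamic random environment. \emph{Electron. J. Probab.} 21, 2016.
\bibitem{BV23} S.~A.~Bethuelsen and F.~V\"ollering. Limit laws for random walks in a dynamic path-cone mixing random environment. arXiv:2303.06756.
\bibitem{CCFS} J.~T.~Chayes, L.~Chayes, D.~S.~Fisher and T.~Spencer. Finite-size scaling and correlation lengths for disordered systems. \emph{Phys. Rev. Lett.} 57, 1986.
\bibitem{CKR} G.~Conchon-Kerjan, D.~Kious and P.-F.~Rodriguez. Sharp threshold for the ballisticity of the random walk on the exclusion process. arXiv:2409.02096.
\bibitem{DNS} A.~De, S.~Nadimpalli and R.~A.~Servedio. Quantitative correlation inequalities via semigroup interpolation. \emph{Proc. ITCS}, 2021.
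\bibitem{HKT} M.~Hil\'ario, D.~Kious and A.~Teixeira. Random walk on the simple symmetric exclusion process. \emph{Comm. Math. Phys.} 379, 2020. arXiv:1906.03167.
\bibitem{Huv} F.~Huveneers. Response to a small external force and fluctuations of a passive particle in a one-dimensional diffusive environment. \emph{Phys. Rev. E} 97, 042116, 2018.
\bibitem{HS15} F.~Huveneers and F.~Simenhaus. Random walk driven by the simple exclusion process. \emph{Electron. J. Probab.} 20, no.~105, 2015.
\bibitem{HS20} F.~Huveneers and F.~Simenhaus. Evolution of a passive particle in a one-dimensional diffusive environment. arXiv:2012.08394.
\bibitem{JM} M.~Jara and O.~Menezes. Symmetric exclusion as a random environment: invariance principle. arXiv:1807.05414.
\bibitem{Lig} T.~M.~Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{PS} M.~Peligrad and S.~Sethuraman. On fractional Brownian motion limits in one dimensional nearest-neighbor symmetric simple exclusion. \emph{ALEA} 4, 2008. arXiv:0711.0017.
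\bibitem{SB} T.~Singha and M.~Barma. Clustering, intermittency and scaling for passive particles on fluctuating surfaces. arXiv:1808.10479.
\bibitem{Tal} M.~Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica} 16, 1996.
\bibitem{TW} B.~T\'oth and W.~Werner. The true self-repelling motion. \emph{Probab. Theory Related Fields} 111, 1998.
\end{thebibliography}

\end{document}
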